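# AMENABILITY OF HECKE OPERATOR ALGEBRAS AND THE GROWTH OF DOUBLE COSETS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the question of when the von Neumann algebra of a Hecke pair is injective and when its C\*-algebras are nuclear. For pairs with subexponential decay we prove that each of these properties is equivalent to subexponential growth of the number of double cosets, and also to nuclearity of the full C\*-algebra of the Schlichting completion. For pairs with property (RD) the condition is polynomial growth. With no decay hypothesis, we show that a closed, cocompact, unimodular group of type-preserving automorphisms of a thick, regular, locally finite Euclidean building has an injective von Neumann algebra if and only if it is Weyl-transitive. Both results come from a Kesten-type inequality, valid for every unimodular Hecke pair whose von Neumann algebra is injective.

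## 1. Introduction

Since the work of Bost and Connes [BC], much effort has gone into deciding which parts of the theory of group C\*-algebras survive when a quotient group is replaced by a *Hecke pair*. This is a group $\Gamma$ with a subgroup $H$ such that each double coset $HxH$ contains a finite number $R(x)$ of right cosets. In [E], Exel proves that the Hecke algebra has a maximum C\*-norm when $H$ is protonormal, and he raises the problem of comparing the full and the reduced completions. See also [KLQ] and [T].

When $H$ is normal, that problem is settled by amenability. Indeed, amenability of $\Gamma/H$ is equivalent to the coincidence of the two completions, to nuclearity of the reduced C\*-algebra [La], and to injectivity of the von Neumann algebra.

For general pairs these conditions come apart. The pair $(SL_2(\mathbf Z[1/p]),SL_2(\mathbf Z))$ is not amenable, yet its Hecke algebra is commutative. So one needs to find out which property of the pair is responsible for the amenability of its operator algebras. In terms of the Schlichting completion $G$, which is a totally disconnected locally compact group, this is the old question of when the group von Neumann algebra $L(G)$ is injective. Houdayer and Morando [HM] call such groups *W\*-amenable* and point out that no group-theoretic characterization of them is known.

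Some cases are understood. Connected groups are always W\*-amenable [C], and for inner amenable groups the condition reduces to amenability [LP]. Building on [HR], it is proved in [HM] that a closed nonamenable group acting minimally on a locally finite tree is W\*-amenable exactly when it is two-transitive on the boundary. For hyperbolic groups, the stronger hypothesis of being type I is treated in [CKM].

The purpose of this paper is to answer the question for two large classes of groups. The starting point is Theorem (3.2). In terms of the normalized generators $\sigma_x$ of [E], it says that if the von Neumann algebra of a unimodular pair is injective, then

$$\sum_x \frac{c_x}{R(x)\,\|\sigma_x\|}\ \le\ \Big\|\sum_x c_x\sigma_x\Big\| \tag{$\dagger$}$$

for all finitely supported $c_x\ge 0$. When $H$ is normal, this is Kesten's criterion for amenability.

Our first main result, Theorem (4.4), concerns finitely generated pairs with *subexponential decay*, a weakening of property (RD). For these, injectivity of the Hecke von Neumann algebra, nuclearity of the reduced Hecke C\*-algebra, W\*-amenability of $G$ and nuclearity of the full algebra $C^*(G)$ are all equivalent to one counting condition: *the number of double cosets of length at most $n$ grows subexponentially*. Under (RD) the condition becomes polynomial growth. By (5.2), this covers every unimodular group acting properly and cocompactly on a locally finite hyperbolic graph or CAT(0) cube complex.

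This should be compared with Jolissaint's theorem that amenable groups with (RD) have polynomial growth [J], and with its versions for Hecke pairs [S2] and quantum groups [Ve]. In [S2] it is the pair that is assumed amenable, and it is cosets that are counted. Here only the algebra is amenable, and the number of cosets may well grow exponentially. The implication from growth to nuclearity is an application of a theorem of Kirchberg and Vaillant [KV], which is used in the same way for trees in [HM]. The converse is what is new.

Our second main result, Theorem (7.4), assumes no decay. It states that a closed, cocompact, unimodular group acting on a thick regular Euclidean building is W\*-amenable if and only if it is Weyl-transitive. The building may have any dimension and may be reducible, for instance a product of trees. It need not come from an algebraic group. This carries the characterization of W\*-amenability in [HM] to higher rank.

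The amalgamated free products used in [HR] and [HM] play no role in our proof. We show instead that a single failure of transitivity, occurring anywhere in the building, makes a typical Hecke operator exponentially too small for $(\dagger)$. The estimate uses folded galleries, a standard device [PRS]. The bound on the number of folds goes back to Lusztig [Lu], and estimates for the radial operators appear in [Va].

We do not characterize W\*-amenability for all totally disconnected groups. The last section shows that growth alone cannot do so.

The sections are as follows.

1. *Introduction.*
2. *Generalities about Hecke pairs.*
3. *A necessary condition for injectivity.*
4. *Growth and decay.*
5. *Pairs with rapid decay.*
6. *Generalities about Euclidean buildings.*
7. *Groups acting on Euclidean buildings.*
8. *Two examples.*

## 2. Generalities about Hecke pairs

It will be convenient to allow finitely many orbits. Throughout, $G$ is a totally disconnected locally compact group acting on a countable set $X$, with compact open stabilizers and finitely many orbits.

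**2.1. Definition.** An *orbital* is a $G$-orbit $D\subseteq X\times X$. We denote by $T_D$ the operator on $\ell^2(X)$ whose matrix is the characteristic function of $D$. The *Hecke algebra* $\mathcal H(G,X)$ is the linear span of the $T_D$. Its norm closure is denoted $C^*_r(G,X)$, and its weak closure $\mathcal M(G,X)$.

The number of nonzero entries in the rows and columns of $T_D$ is bounded. Hence $T_D$ is a bounded operator, and $\mathcal H(G,X)$ is a unital \*-algebra. We will often use that $\|A\|\le\|B\|$ whenever $0\le A\le B$ entrywise.

Given a Hecke pair $(\Gamma,H)$, take $X=H\backslash\Gamma$ and let $G$ be the closure of the image of $\Gamma$ in the permutation group of $X$. This is the Schlichting completion [T], [KLQ]. The orbitals are the sets $\{(Hs,Ht):st^{-1}\in HxH\}$, and the corresponding operators are the $R(x)\sigma_x$, in the notation of [E]. So $\mathcal H(G,X)$ is the usual Hecke algebra.

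Fix a set $X_0=\{x_1,\dots,x_r\}$ of orbit representatives, and let $p_i\in C_c(G)$ be the averaging projection of the stabilizer $G_{x_i}$. Identify $\ell^2(G/G_{x_i})$ with the right $G_{x_i}$-invariant functions in $L^2(G)$. The right regular representation then identifies $C^*_r(G,X)$ and $\mathcal M(G,X)$ with the corners of $M_r(C^*_r(G))$ and $M_r(L(G))$ given by the projection $\mathrm{diag}(p_1,\dots,p_r)$. The standard permanence properties [BO] therefore give:

**2.2. Proposition.** *If $C^*(G)$ is nuclear, then so is $C^*_r(G)$. If $C^*_r(G)$ is nuclear, then $C^*_r(G,X)$ is nuclear and $L(G)$ is injective. Either of these last two conditions implies that $\mathcal M(G,X)$ is injective.*

Let $\mu$ be a left Haar measure, and put $m(x)=1/\mu(G_x)$ for $x\in X_0$. We normalize $\mu$ so that $m$ is a probability measure on $X_0$. For $T\in\mathcal M(G,X)$ put

$$\tau(T)=\sum_{x\in X_0}m(x)\,T(x,x),\qquad \|T\|_2^2=\tau(TT^*).$$

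The elements of $\mathcal M(G,X)$ commute with $G$, so $\tau$ is a faithful normal state. The $T_D$ are pairwise orthogonal for $\|\cdot\|_2$. We write

$$|D|=\|T_D\|_2^2=\sum_{x\in X_0}m(x)\,\#\{y:(x,y)\in D\}.$$

Suppose now that $G$ is unimodular. Then every $G$-invariant function $F\ge0$ on $X\times X$ satisfies the *mass transport identity*

$$\sum_{x\in X_0}m(x)\sum_{y\in X}F(x,y)=\sum_{y\in X_0}m(y)\sum_{x\in X}F(x,y). \tag{2.3}$$

Indeed, if $F$ is the characteristic function of the orbit of $(x,y)$, both sides equal $1/\mu(G_x\cap G_y)$. It follows that $\tau$ is a trace. For a unimodular Hecke pair, $|D|$ is the number $R(x)$ attached to the double coset.

## 3. A necessary condition for injectivity

By Connes' theorem, an injective von Neumann algebra $M$ is semidiscrete [C]. Hence the product map on $M\otimes M'$ is contractive for the minimal norm [EL]. If $\tau$ is a faithful normal tracial state, we may apply this in $L^2(M,\tau)$ and evaluate at the trace vector. This gives the well known inequality

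$$\sum_i\tau(a_ia_i^*)\le\Big\|\sum_i a_i\otimes\overline{a_i}\Big\|_{\min},\qquad a_1,\dots,a_n\in M. \tag{3.1}$$

**3.2. Theorem.** *Suppose that $G$ is unimodular and $\mathcal M(G,X)$ is injective. Then, for every finitely supported family of numbers $c_D\ge0$,*

$$\sum_D c_D\,\frac{|D|}{\|T_D\|}\ \le\ \Big\|\sum_D c_DT_D\Big\|.$$

*Proof.* Apply (3.1) to the operators $a_D=(c_D/\|T_D\|)^{1/2}\,T_D$, whose matrices are real. The left-hand side of the statement is then at most the norm of

$$S=\sum_D c_D\,T_D\otimes\frac{T_D}{\|T_D\|}.$$

View a vector $\xi\in\ell^2(X)\otimes\ell^2(X)$ as an $\ell^2(X)$-valued function on $X$, and put $|\xi|(x)=\|\xi(x)\|$. The second tensor factors in $S$ are contractions and the first have nonnegative entries. So, pointwise,

$$|S\xi|\le\sum_D c_DT_D|\xi|.$$

Therefore $\|S\|\le\|\sum_D c_DT_D\|$. ∎

For a Hecke pair this is $(\dagger)$, after a change of normalization.

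## 4. Growth and decay

In this section and the next we assume that $X$ carries a connected, locally finite, $G$-invariant graph structure, with metric $d$. Such a structure exists exactly when $G$ is compactly generated. For a Hecke pair, this means that $\Gamma$ is generated by $H$ and a finite set. The *length* of an orbital is the distance between the two points of any of its pairs.

**4.1. Definition.** Let $\mathcal H_n$ be the span of the $T_D$ with $D$ of length at most $n$. Put

$$N(n)=\dim\mathcal H_n,\qquad \beta(n)=\sup\{\|T\|:T\in\mathcal H_n,\ \|T\|_2\le1\}.$$

We say that $(G,X)$ has

(i) *subexponential growth* if $\liminf N(n)^{1/n}=1$,

(ii) *polynomial growth* if $N$ is bounded by a polynomial,

(iii) *subexponential decay* if $\lim\beta(n)^{1/n}=1$,

(iv) *property* (RD) if $\beta$ is bounded by a polynomial.

Any two invariant graph metrics are bi-Lipschitz equivalent, so these notions do not depend on the graph. For a Hecke pair, $N(n)$ counts the double cosets of length at most $n$, and (iv) is the property studied in [S1]. For subexponential versions of (RD) in discrete groups, see for instance [AGKP].

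**4.2. Lemma.** *If $(G,X)$ has subexponential decay, then $G$ is unimodular.*

*Proof.* Fix $o\in X$. Given $g\in G$, let $D$ be the orbit of $(o,go)$. Its nonzero rows have $R_1=[G_o:G_o\cap G_{go}]$ entries, and its nonzero columns have $R_2=[G_{go}:G_o\cap G_{go}]$ entries. Thus $\|T_D\|^2\ge R_2$ and $\|T_D\|_2^2\le R_1$, so that

$$\beta(d(o,go))^2\ \ge\ \frac{R_2}{R_1}=\frac{\mu(gG_og^{-1})}{\mu(G_o)}.$$

The right-hand side is a homomorphism in $g$, namely the modular function or its inverse. Replacing $g$ by $g^{\pm n}$ and letting $n\to\infty$, we see that it equals $1$. ∎

We will use the following theorem of Kirchberg and Vaillant [KV]. *If a unital C\*-algebra is generated by a finite-dimensional self-adjoint subspace $V$ containing $1$, and $(\dim V^n)^{1/n}\to1$, then it is nuclear.*

**4.3. Proposition.** *If $(G,X)$ has subexponential growth, then $C^*(G)$ is nuclear, and so is every C\*-completion of $\mathcal H(G,X)$.*

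*Proof.* Fix $o\in X$, and let $K$ be an open subgroup of $G_o$. Let $V$ be a finite-dimensional self-adjoint space of $K$-bi-invariant functions in $C_c(G)$ that contains the averaging projection $p_K$.

Choose an integer $c\ge1$ such that the functions in $V$ are supported in $\{g:d(o,go)\le c\}$. The functions in $V^n$ are then $K$-bi-invariant and supported in $\{g:d(o,go)\le cn\}$. Hence

$$\dim V^n\le[G_o:K]^2\,N(cn).$$

The sequence $\dim V^n$ is submultiplicative, so its $n$-th root has a limit. By hypothesis this limit is $1$. So $V$ generates a nuclear C\*-subalgebra of $C^*(G)$, with unit $p_K$.

As $K$ and $V$ vary, these subalgebras form a directed family with dense union. Therefore $C^*(G)$ is nuclear. The same argument, with $V$ the image of $\mathcal H_c$, applies to any C\*-completion of $\mathcal H(G,X)$. ∎

We can now prove the first main result.

**4.4. Theorem.** *Suppose that $(G,X)$ has subexponential decay. Then the following are equivalent:*

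(i) *$\mathcal M(G,X)$ is injective,*

(ii) *$C^*_r(G,X)$ is nuclear,*

(iii) *$L(G)$ is injective,*

(iv) *$C^*_r(G)$ is nuclear,*

(v) *$C^*(G)$ is nuclear,*

(vi) *$(G,X)$ has subexponential growth,*

(vii) *$N(n)\le\beta(n)^4$ for every $n$.*

*Proof.* Clearly (vii) implies (vi), and (vi) implies (v) by (4.3). By (2.2), condition (v) implies each of (i)–(iv), and each of these implies (i). It remains to prove that (i) implies (vii).

By (4.2), $G$ is unimodular, so (3.2) applies. Take $c_D=|D|^{-1/2}$ if $D$ has length at most $n$, and $c_D=0$ otherwise.

Since $\|T_D\|\le\beta(n)|D|^{1/2}$, the left-hand side of (3.2) is at least $N(n)/\beta(n)$. The operator on the right-hand side is a sum of $N(n)$ orthonormal elements of $\mathcal H_n$, so its norm is at most $\beta(n)N(n)^{1/2}$. Thus

$$N(n)/\beta(n)\le\beta(n)N(n)^{1/2},$$

which is (vii). ∎

Note that (i) concerns a single corner of the regular representation, whereas (v) concerns all unitary representations of $G$. Note also that, by (4.3), these conditions make the full Hecke C\*-algebra nuclear whenever it exists.

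## 5. Pairs with rapid decay

The following is immediate from (4.4).

**5.1. Corollary.** *If $(G,X)$ has property (RD), then conditions (4.4.i–v) are equivalent to polynomial growth. In particular, $N$ is either bounded by a polynomial or satisfies $\liminf N(n)^{1/n}>1$.*

To apply this we need (RD) for non-discrete groups. The centroid argument of Chatterji and Ruane [CR], see also [Sa], adapts once counting is replaced by mass transport.

**5.2. Proposition.** *Let $G$ be unimodular. Suppose given subsets $J(x,y)=J(y,x)$ of $X$, depending $G$-equivariantly on $x,y\in X$, together with a constant $c$ and a polynomial $P$, such that for all $x,y,z$ and $n$:*

(i) *$J(x,y)\cap J(y,z)\cap J(z,x)\neq\emptyset$,*

(ii) *$J(x,y)\subseteq B(x,d(x,y)+c)$,*

(iii) *$J(x,y)\cap B(x,n)$ has at most $P(n)$ elements.*

*Then $(G,X)$ has property (RD).*

*Proof.* Let $T\in\mathcal H_n$. Put $P_n=P(n+c)$, and let $m_0$ be the least value of $m$. The function

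$$F(w)=\sum_{(x,y):\,w\in J(x,y)}|T(x,y)|^2$$

is $G$-invariant. By (2.3), (ii) and (iii),

$$\sum_{w\in X_0}m(w)F(w)=\sum_{x\in X_0}m(x)\sum_y|T(x,y)|^2\,\#J(x,y)\le P_n\|T\|_2^2.$$

So $F\le P_n\|T\|_2^2/m_0$ everywhere.

Fix $z\in X$, and put $S_w=\{x:w\in J(x,z),\ d(x,w)\le n+c\}$. By (iii), each $x$ belongs to at most $P_n$ of the sets $S_w$. If $T(x,y)\ne0$, then by (i) and (ii) there is $w\in J(x,y)$ with $x,y\in S_w$. Two applications of the Cauchy–Schwarz inequality now give

$$|\langle T\xi,\eta\rangle|\le\sum_wF(w)^{1/2}\,\|1_{S_w}\xi\|\,\|1_{S_w}\eta\|\le m_0^{-1/2}P_n^{3/2}\,\|T\|_2\,\|\xi\|\,\|\eta\|.\qquad∎$$

In a hyperbolic graph of bounded degree, one may take for $J(x,y)$ a fixed neighborhood of the union of the geodesics from $x$ to $y$. On the vertex set of a finite-dimensional CAT(0) cube complex, one may take the combinatorial interval [CR]. We therefore obtain:

**5.3. Corollary.** *Let $G$ be a closed, cocompact, unimodular group of automorphisms of a locally finite hyperbolic graph or CAT(0) cube complex. Then $L(G)$ is injective if and only if $C^*(G)$ is nuclear, if and only if the number of orbits of a vertex stabilizer on the ball of radius $n$ about that vertex grows polynomially.*

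## 6. Generalities about Euclidean buildings

Our reference for buildings is [AB]. Let $(W,S)$ be a finite product of irreducible affine Coxeter systems, acting on a Euclidean space. We identify $w\in W$ with the alcove $wA_0$, where $A_0$ is the open fundamental alcove. We let $\nu$ be the number of positive roots of the underlying finite root system.

Let $X$ be the set of chambers of a building of type $(W,S)$, with Weyl distance $\delta:X\times X\to W$. We assume that the building is *thick, regular and locally finite*. This means that each $s$-panel has $q_s+1$ chambers, where $2\le q_s<\infty$.

Put $q=\max q_s$, and let $q_w$ be the product of the $q_s$ along a reduced word for $w$. It is the number of chambers $y$ with $\delta(x,y)=w$, for any given $x$. We write $T_w$ for the operator whose matrix is the characteristic function of $\{\delta=w\}$.

In this section and the next, *$G$ is a closed unimodular group of type-preserving automorphisms, with finitely many orbits on $X$.* One says that $G$ is *Weyl-transitive* if each set $\{\delta=w\}$ is a single orbital.

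A map $\varphi$ from a subset of $W$ to $X$ is an *isometry* if $\delta(\varphi(a),\varphi(b))=a^{-1}b$ for all $a,b$. We write $[a,b]$ for the set of alcoves lying on minimal galleries from $a$ to $b$. Equivalently, these are the alcoves that no wall separates from both $a$ and $b$. We will use three standard facts.

**(B1)** If $\ell(vw)=\ell(v)+\ell(w)$, then $\delta(x,y)=vw$ if and only if there is a chamber $u$ with $\delta(x,u)=v$ and $\delta(u,y)=w$. This $u$ is unique. Consequently, two isometries $W\to X$ that agree at $a$ and $b$ agree on $[a,b]$.

**(B2)** Every isometry from a subset of $W$ to $X$ extends to $W$.

**(B3)** Let $\varphi:W\to X$ be an isometry, and let $a,a'$ be adjacent alcoves. Let $c\ne\varphi(a)$ be a chamber in the panel containing $\varphi(a)$ and $\varphi(a')$. Then there is an isometry $W\to X$ that sends $a'$ to $c$ and agrees with $\varphi$ on all alcoves on the same side as $a$ of the wall between $a$ and $a'$.

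Fix a translation $t\in W$ by a regular vector $\lambda$. Then $\ell(t^n)=n\ell(t)$, and the intervals $[t^{-j},t^j]$ increase to $W$.

Choose $e\in A_0$ such that the segment from $e$ to $e+\lambda$ meets the walls one at a time. This segment determines a reduced word $s_1\cdots s_L$ for $t$. For $t^n$ we always use this word repeated $n$ times, and we denote it $s_1\cdots s_{nL}$.

**6.1. Definition.** Fix a chamber $z$. If $\delta(x,y)=t^n$, let $x=x_0,\dots,x_{nL}=y$ be the unique gallery of type $s_1\cdots s_{nL}$ from $x$ to $y$. Put $v_j=\delta(z,x_j)$. We say that $j$ is a *fold* of $(x,y)$ if $v_j=v_{j-1}$.

By the building axioms, $v_j=v_{j-1}s_j$ when $j$ is not a fold. A fold at $j$ is possible only if $\ell(v_{j-1}s_j)<\ell(v_{j-1})$.

The next bound is a case of Lusztig's [Lu]. We include a proof.

**6.2. Lemma.** *Every pair $(x,y)$ with $\delta(x,y)=t^n$ has at most $\nu$ folds.*

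*Proof.* Put $w_j=s_1\cdots s_j$. For $0\le r\le n$, define

$$p(r)=v_jw_j^{-1}(e+r\lambda)\quad\text{when } e+r\lambda\text{ lies in the closure of the alcove } w_j.$$

This is a continuous path. Its velocity $u$ always lies in the orbit of $\lambda$ under the finite Weyl group, so it is regular. The path is straight except at the folds. At a fold $j$ it is reflected in the wall between $v_{j-1}$ and $v_{j-1}s_j$, and this wall separates $A_0$ from $v_{j-1}$.

Choose $o\in A_0$ such that $p-o$ is regular at each fold. Consider

$$\kappa=\#\{\text{roots }\gamma:\ \gamma(p-o)>0>\gamma(u)\}.$$

We have $0\le\kappa\le\nu$, and $\kappa$ does not increase along the straight pieces.

At a fold, write the wall as $\{\alpha=b\}$ with $\alpha(o)<b$. The path arrives from the side $\alpha>b$, so $\alpha(p-o)>0>\alpha(u)$. Here $\kappa$ is the number of root hyperplanes separating the Weyl chambers of $p-o$ and $u$, and $\ker\alpha$ is one of them. Reflecting a Weyl chamber in a hyperplane that separates it from another strictly decreases the distance between the two. So $\kappa$ strictly decreases at each fold. ∎

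Given $E\subseteq\{\delta=t^n\}$ and $I\subseteq\{1,\dots,nL\}$, let $T_E^I$ be the operator whose matrix is the characteristic function of the set of pairs in $E$ whose set of folds is $I$.

For such a pair, $v=\delta(z,x)$ determines all the $v_j$. In particular $\delta(z,y)=v\prod_{j\notin I}s_j$. So $T_E^I$ is an orthogonal direct sum of *blocks* indexed by $v$, and distinct blocks involve disjoint sets of rows and disjoint sets of columns.

**6.3. Lemma.** *One has $\|T_E^I\|\le q^{|I|/2}\,q_{t^n}^{1/2}$. If $E=\{\delta=t^n\}$ and $I=\emptyset$, then each block has constant row sums and constant column sums, and their product is $q_{t^n}$.*

*Proof.* We may suppose that $E=\{\delta=t^n\}$. Each $s$-panel has one chamber nearest to $z$, and its other $q_s$ chambers all have the same Weyl distance from $z$.

Consider a nonzero block. The number of choices for $x_j$, given $x_{j-1}$, is $q_{s_j}$, $1$ or $q_{s_j}-1$, according to whether $\ell(v_j)$ is greater than, less than, or equal to $\ell(v_{j-1})$. The corresponding numbers of choices for $x_{j-1}$, given $x_j$, are $1$, $q_{s_j}$ and $q_{s_j}-1$.

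So the row sums and column sums are constant. Their product is at most $q^{|I|}q_{t^n}$, with equality when $I=\emptyset$. The norm estimate follows from the Schur test. ∎

The next lemma uses both thickness and unimodularity.

**6.4. Lemma.** *For any chambers $c$ and $c'$ there are $g\in G$ and $n\ge0$ with $\delta(c,gc')=t^n$.*

*Proof.* Identify the $G$-invariant functions on $X$ with $L^2(X_0,m)$, and let $P_s=T_s/q_s$ act on this space. By (2.3), $P_s$ is self-adjoint. It fixes the constants, so it preserves the integral with respect to $m$. The relation $T_s^2=(q_s-1)T_s+q_s$ shows that its eigenvalues lie in $\{1,-1/q_s\}$. Since $q_s\ge2$, the equality $\|P_sf\|=\|f\|$ forces $P_sf=f$.

Fix $c$, and let $f$ be the characteristic function of the set of chambers $c'$ for which the conclusion holds. This set is nonempty and $G$-invariant. By (B1), the operator $P_t=P_{s_1}\cdots P_{s_L}=T_t/q_t$ satisfies $P_tf\ge f$. Comparing integrals gives $P_tf=f$.

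Comparing norms now gives $P_{s_L}f=f$, then $P_{s_{L-1}}f=f$, and so on. Every $s\in S$ occurs in the word for $t$, because $t$ has infinite order in each irreducible factor of $W$. So $f$ is constant on every panel, and hence $f=1$. ∎

## 7. Groups acting on Euclidean buildings

We begin by locating a failure of Weyl-transitivity at a single panel.

**7.1. Definition.** Let $\varphi:W\to X$ be an isometry. Let $a,a'$ be adjacent alcoves, separated by a wall $\Pi$. Let $Z$ be a finite set of alcoves that contains $a$ and lies on the same side of $\Pi$ as $a$. We call $(Z,a,a')$ a *defect* of $\varphi$ at $\Pi$ if the pointwise stabilizer of $\varphi(Z)$ in $G$ is not transitive on the chambers other than $\varphi(a)$ in the panel containing $\varphi(a)$ and $\varphi(a')$.

Being a defect depends only on the restriction of $\varphi$ to $Z\cup\{a'\}$. It is unaffected by composing $\varphi$ with an element of $G$.

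Write a wall as $\{\alpha=b\}$, with the root $\alpha$ chosen so that $\alpha(\lambda)>0$. A defect at this wall will be called *forward* if $Z$ lies in $\{\alpha<b\}$, and *backward* otherwise.

**7.2. Lemma.** *Suppose that $G$ is not Weyl-transitive. Then there are $k\ge1$, a root $\alpha$ with $\alpha(\lambda)>0$, numbers $b_-<b_+$, and an isometry $\psi:W\to X$ with*

(i) *a forward defect at the wall $\Pi_+=\{\alpha=b_+\}$, and*

(ii) *a backward defect at the wall $\Pi_-=\{\alpha=b_-\}$,*

*such that all the alcoves involved in the two defects lie in $[1,t^k]$.*

*Proof.* Suppose first that no isometry has a defect. Take $Z=\{1,w\}$, $a=w$ and $a'=ws$, where $\ell(ws)>\ell(w)$. Induction on the length then shows that $G_x$ is transitive on $\{y:\delta(x,y)=w\}$, for all $x$ and $w$. Each panel has at least three chambers, so it follows that all its chambers lie in one $G$-orbit. Hence $G$ is transitive on $X$, and therefore Weyl-transitive.

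So some isometry has a defect, say at the wall $\Pi=\{\alpha=b\}$, where $\alpha(\lambda)>0$. Precomposing with the reflection in $\Pi$, we get a second isometry with a defect at $\Pi$, of the opposite kind. Of these two isometries, let $\varphi_+$ be the one with the forward defect and $\varphi_-$ the other. Choose $j\ge1$ such that $[t^{-j},t^j]$ contains all the alcoves involved in both defects.

By (6.4), after composing $\varphi_+$ with an element of $G$, we may assume that

$$\delta(\varphi_-(t^j),\varphi_+(t^{-j}))=t^n$$

for some $n\ge0$. Put $k=4j+n$. By (B1), $\delta(\varphi_-(t^{-j}),\varphi_+(t^j))=t^k$. By (B2), there is an isometry $\psi$ with $\psi(1)=\varphi_-(t^{-j})$ and $\psi(t^k)=\varphi_+(t^j)$.

The uniqueness in (B1) gives

$$\psi(t^ju)=\varphi_-(u),\qquad \psi(t^{3j+n}u)=\varphi_+(u),\qquad \text{for all } u\in[t^{-j},t^j].$$

Both $t^j[t^{-j},t^j]$ and $t^{3j+n}[t^{-j},t^j]$ are contained in $[1,t^k]$. So we may take $b_-=b+j\alpha(\lambda)$ and $b_+=b+(3j+n)\alpha(\lambda)$. ∎

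The order of the two walls matters. The half-spaces $\{\alpha<b_+\}$ and $\{\alpha>b_-\}$ cover the whole space. As a result, one of the two defects can be used wherever the base chamber $z$ lies.

**7.3. Lemma.** *In the situation of (7.2), let $E$ be the orbital of $(\psi(1),\psi(t^k))$. Put $Q=q_{t^k}$ and $\theta=(1-1/Q)^{1/2}$. Then*

$$\|T_E^\emptyset\|\le\theta\,Q^{1/2}.$$

*Proof.* Fix $v\in W$. We compare the $v$-block of $T_E^\emptyset$ with the *full block*, meaning the one for $\{\delta=t^k\}$ in place of $E$. By (6.3), the full block has row sums $r$ and column sums $r'$, with $rr'=Q$.

Let $(x,y)\in E$ belong to the $v$-block, so that $\delta(z,x)=v$ and $\delta(z,y)=vt^k$. By (B2) there is an isometry $\chi:W\to X$ with

$$\chi(1)=x,\qquad\chi(t^k)=y,\qquad\chi(v^{-1})=z.$$

By (B1), $\chi$ agrees on $[1,t^k]$ with $g\psi$, for some $g\in G$. So $\chi$ has the same two defects as $\psi$. Each of $\Pi_\pm$ separates two alcoves of $[1,t^k]$. Hence it separates $1$ from $t^k$, with $1$ on the side where $\alpha$ is smaller.

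Suppose first that the alcove $v^{-1}$ lies in $\{\alpha<b_+\}$. Let $(Z,a,a')$ be the forward defect. In the corresponding panel, choose a chamber $c\ne\chi(a)$ that is not in the orbit of $\chi(a')$ under the pointwise stabilizer of $\chi(Z)$.

By (B3), there is an isometry $\chi'$ that agrees with $\chi$ on $\{\alpha<b_+\}$ and satisfies $\chi'(a')=c$. In particular $\chi'(1)=x$ and $\chi'(v^{-1})=z$. Put $y'=\chi'(t^k)$. The gallery from $x$ to $y'$ lies, together with $z$, in the apartment $\chi'(W)$. So it has no folds, and $(x,y')$ belongs to the full block.

However, $(x,y')\notin E$. Otherwise some $h\in G$ would fix $x$ and send $y$ to $y'$. Then $h\chi=\chi'$ on $[1,t^k]$, by (B1). So $h$ would fix $\chi(Z)$ pointwise and send $\chi(a')$ to $c$, contrary to the choice of $c$.

Thus, for such $v$, every row of the $v$-block of $T_E^\emptyset$ has sum at most $r-1\le\theta^2r$.

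If instead $v^{-1}$ lies in $\{\alpha>b_+\}$, then it lies in $\{\alpha>b_-\}$, and we use the backward defect in the same way. This time $\chi'$ agrees with $\chi$ on $\{\alpha>b_-\}$, so that $\chi'(t^k)=y$ and $\chi'(v^{-1})=z$. The pair $(\chi'(1),y)$ belongs to the full block but not to $E$. So every column has sum at most $r'-1\le\theta^2r'$.

In either case, the Schur test bounds the norm of the block by $\theta(rr')^{1/2}=\theta Q^{1/2}$. ∎

We come to the second main result.

**7.4. Theorem.** *Let $G$ be a closed, unimodular group of type-preserving automorphisms of a thick, regular, locally finite Euclidean building. Suppose that $G$ has finitely many orbits on the set $X$ of chambers. Then the following are equivalent:*

(i) *$\mathcal M(G,X)$ is injective,*

(ii) *$C^*_r(G,X)$ is nuclear,*

(iii) *$L(G)$ is injective,*

(iv) *$C^*_r(G)$ is nuclear,*

(v) *$C^*(G)$ is nuclear,*

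(vi) *$G$ is Weyl-transitive.*

*Proof.* Under (vi), the orbitals are indexed by $W$, which has polynomial growth. So (v) holds by (4.3), applied to the chamber graph. In view of (2.2), it remains to prove that (i) implies (vi).

Suppose that (i) holds and (vi) fails. Let $k$, $E$, $Q$ and $\theta$ be as in (7.2) and (7.3). For $n\ge1$, put

$$C_n=(nkL+1)^\nu\,q^{\nu/2}.$$

By (6.2), only sets $I$ with $|I|\le\nu$ occur as sets of folds for pairs at Weyl distance $t^{nk}$. There are at most $(nkL+1)^\nu$ such sets. So (6.3) gives

$$\|T_{t^{nk}}\|\le C_n\,Q^{n/2}. \tag{7.4.1}$$

Let $D\subseteq\{\delta=t^{nk}\}$ be an orbital. A pair $(y_0,y_n)\in D$ determines unique chambers $y_1,\dots,y_{n-1}$ with $\delta(y_{i-1},y_i)=t^k$ for all $i$. The orbital $D_i$ of $(y_{i-1},y_i)$ depends only on $D$. Let $e(D)$ be the number of indices $i$ with $D_i=E$.

A set of folds $I$ splits into sets of folds $I_1,\dots,I_n$ for the $n$ pieces, and entrywise

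$$T_D^I\le T_{D_1}^{I_1}\cdots T_{D_n}^{I_n}.$$

When $|I|\le\nu$, at least $e(D)-\nu$ of these factors equal $T_E^\emptyset$. We estimate those by (7.3) and the others by (6.3). Summing over $I$, we obtain

$$\|T_D\|\le C_n\,\theta^{\,e(D)-\nu}\,Q^{n/2}. \tag{7.4.2}$$

Now apply (3.2), with $c_D=1$ for the orbitals contained in $\{\delta=t^{nk}\}$ and $c_D=0$ for the others. Together with (7.4.1) and (7.4.2), this gives

$$\sum_D\frac{|D|}{Q^n}\,\theta^{-e(D)}\ \le\ \theta^{-\nu}\,C_n^2. \tag{7.4.3}$$

The left-hand side is an expected value. Choose $y_0\in X_0$ at random with law $m$. Then choose each $y_i$ uniformly among the $Q$ chambers at Weyl distance $t^k$ from $y_{i-1}$. The pair $(y_0,y_n)$ lies in $D$ with probability $|D|/Q^n$.

As seen in the proof of (6.4), $P_t$ preserves the integral with respect to $m$. So the orbit of each $y_i$ has law $m$, and each pair $(y_{i-1},y_i)$ lies in $E$ with probability $|E|/Q$. The expected value of $e(D)$ is therefore $n|E|/Q$. By Jensen's inequality and (7.4.3),

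$$\theta^{-n|E|/Q}\le\theta^{-\nu}\,C_n^2\qquad\text{for all } n\ge1.$$

Since $\theta<1$ and $|E|>0$, the left-hand side grows exponentially in $n$. The right-hand side is a polynomial in $n$. This contradiction completes the proof. ∎

Type I von Neumann algebras are injective. So a group as in (7.4) whose regular representation is of type I must be Weyl-transitive.

The theorem applies in particular to closed cocompact unimodular groups of type-preserving automorphisms of a finite product of biregular trees, with all degrees at least three. Such a group is W\*-amenable exactly when it is Weyl-transitive on the product.

## 8. Two examples

The decay hypothesis in (4.4) cannot be dropped, even for the subnormal pairs of [E].

**8.1. Example.** Let $\Gamma=\mathbf Z[1/2]\rtimes\mathbf Z$, where the generator of $\mathbf Z$ acts by multiplication by $2$. Let $H$ be the subgroup $\mathbf Z\subseteq\mathbf Z[1/2]$. The Schlichting completion $\mathbf Q_2\rtimes\mathbf Z$ is amenable, so its C\*-algebra is nuclear.

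The elements $j/2^n$, for $0\le j<2^n$, lie in distinct double cosets. Each has length at most $2n$ for the Bass–Serre tree. So the growth is exponential.

In the known geometric situations, amenability of the operator algebras comes with a cocompact amenable subgroup. See [CKM] and [HM], and [M] for Gelfand pairs. Subexponential growth does not force this in general.

**8.2. Proposition.** *There is a compactly generated totally disconnected group $G$ with a compact open subgroup $K$, such that $(G,G/K)$ has subexponential growth and $G$ has no cocompact amenable subgroup. In particular, $C^*(G)$ is nuclear for this $G$.*

*Proof.* Let $A$ be the group of type-preserving automorphisms of the 3-regular tree, and let $B$ be the stabilizer of an edge. The double cosets of $B$ in $A$ are indexed by the infinite dihedral group $D_\infty$.

Let $\Lambda$ be the first Grigorchuk group, and let $Y$ be the orbit of the ray $111\ldots$. Let $A^{(Y)}$ be the group of functions $Y\to A$ that take values in $B$ at all but finitely many points. Put

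$$G=A^{(Y)}\rtimes\Lambda,\qquad K=B^Y.$$

The double cosets of $K$ are indexed by the permutational wreath product $D_\infty\wr_Y\Lambda$. If $s$ is one of its standard generators, then $KwK\cdot KsK\subseteq KwK\cup KwsK$. So $G$ is compactly generated, and $N(n)$ is bounded by the growth function of this wreath product. Bartholdi and Erschler [BE] proved that $F\wr_Y\Lambda$ has subexponential growth whenever the finitely generated group $F$ does. So $(G,G/K)$ has subexponential growth, and $C^*(G)$ is nuclear by (4.3).

Let $\Omega$ be the space of ends of the tree, so that $G$ acts on the compact space $\Omega^Y$. Suppose that $G$ has a cocompact amenable subgroup. It fixes some probability measure $\rho$ on $\Omega^Y$, so the orbit $G\rho$ is weak\* compact.

The group $A$ can push any probability measure on $\Omega$ arbitrarily close to any Dirac measure. Doing this in finitely many coordinates at a time, we see that $G\rho$ contains every Dirac measure on $\Omega^Y$. So $G$ is transitive on $\Omega^Y$. Since $G/K$ is countable, $K$ has only countably many orbits there. But $B$ has two orbits on $\Omega$, so $K$ has uncountably many orbits on $\Omega^Y$. This is a contradiction. ∎

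The growth in this example is not polynomial, which leaves the following open.

**8.3. Question.** Does polynomial growth of the double cosets imply that $G$ has a cocompact amenable subgroup?

By (5.1), a positive answer would show that every W\*-amenable group with property (RD) has such a subgroup.

## References

[AB] P. Abramenko and K. S. Brown, "Buildings: Theory and Applications", Graduate Texts in Mathematics 248, Springer, 2008.

[AGKP] N. Alam, J. Gondek, M. Kalantar and R. Pham, "Growth conditions for topological freeness", arXiv:2602.15009.

[BC] J.-B. Bost and A. Connes, "Hecke algebras, type III factors and phase transitions with spontaneous symmetry breaking in number theory", *Selecta Math.* 1 (1995).

[BE] L. Bartholdi and A. Erschler, "Growth of permutational extensions", *Invent. Math.* 189 (2012).

[BO] N. P. Brown and N. Ozawa, "C\*-Algebras and Finite-Dimensional Approximations", Graduate Studies in Mathematics 88, AMS, 2008.

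[C] A. Connes, "Classification of injective factors", *Ann. of Math.* 104 (1976).

[CKM] P.-E. Caprace, M. Kalantar and N. Monod, "A type I conjecture and boundary representations of hyperbolic groups", *Proc. London Math. Soc.* 127 (2023).

[CR] I. Chatterji and K. Ruane, "Some geometric groups with rapid decay", *Geom. Funct. Anal.* 15 (2005).

[E] R. Exel, "Hecke algebras for protonormal subgroups", arXiv preprint, May 2005.

[EL] E. G. Effros and E. C. Lance, "Tensor products of operator algebras", *Adv. Math.* 25 (1977).

[HM] C. Houdayer and B. Morando, "The type I conjecture for locally compact groups acting on trees", arXiv:2611.34793.

[HR] C. Houdayer and S. Raum, "Locally compact groups acting on trees, the type I conjecture and non-amenable von Neumann algebras", *Comment. Math. Helv.* 94 (2019).

[J] P. Jolissaint, "Rapidly decreasing functions in reduced C\*-algebras of groups", *Trans. Amer. Math. Soc.* 317 (1990).

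[KLQ] S. Kaliszewski, M. B. Landstad and J. Quigg, "Hecke C\*-algebras, Schlichting completions and Morita equivalence", *Proc. Edinb. Math. Soc.* 51 (2008).

[KV] E. Kirchberg and G. Vaillant, "On C\*-algebras having subexponential, polynomial and linear growth", *Invent. Math.* 108 (1992).

[La] E. C. Lance, "On nuclear C\*-algebras", *J. Funct. Anal.* 12 (1973).

[LP] A. T.-M. Lau and A. L. T. Paterson, "Inner amenable locally compact groups", *Trans. Amer. Math. Soc.* 325 (1991).

[Lu] G. Lusztig, "Cells in affine Weyl groups", *Adv. Stud. Pure Math.* 6 (1985).

[M] N. Monod, "Gelfand pairs admit an Iwasawa decomposition", *Math. Ann.* 378 (2020).

[PRS] J. Parkinson, A. Ram and C. Schwer, "Combinatorics in affine flag varieties", *J. Algebra* 321 (2009).

[S1] V. Shirbisheh, "Property (RD) for Hecke pairs", arXiv:1203.6308.

[S2] V. Shirbisheh, "Length functions and property (RD) for locally compact Hecke pairs", arXiv:1412.1208.

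[Sa] M. Sapir, "The Rapid Decay property and centroids in groups", arXiv:1405.0757.

[T] K. Tzanev, "Hecke C\*-algebras and amenability", *J. Operator Theory* 50 (2003).

[Va] A. Valette, "On the Haagerup inequality and groups acting on $\tilde A_n$-buildings", *Ann. Inst. Fourier* 47 (1997).

[Ve] R. Vergnioux, "The property of rapid decay for discrete quantum groups", *J. Operator Theory* 57 (2007).
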